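\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem*{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newcommand{\cH}{\mathcal H}
\newcommand{\cT}{\mathcal T}
\newcommand{\cW}{\mathcal W}
\newcommand{\cE}{\mathcal E}
\newcommand{\ad}{\mathrm{ad}}

\begin{document}

\title{The lifetime of the quasi-state in the Fermi-Pasta-Ulam problem:\\
from power laws to a stretched exponential}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
A lower bound of Nekhoroshev type is proved for the time to equipartition of the Fermi-Pasta-Ulam $\alpha$-model, with an exponent independent of the size $N$ of the chain. The fundamental mode is initially excited with an energy of order $E$. The other modes carry a random perturbation whose spectrum decays almost as fast as that of the $q$-breather. If $E=N^{-a}$ with any $a>3$, then, with probability tending to one as $N\to\infty$, the modal energy spectrum stays frozen for a time $\exp(N^{c})$, with $c>0$. Closer to the threshold $E\approx N^{-3}$, up to a power of $\ln N$ from it, the time is a stretched exponential of $1/(EN^3)$. The proof decouples the tail of the spectrum and then freezes the low modes one at a time, using their initial energies to detune the resonances.
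\end{abstract}

\section{Introduction}

The Fermi-Pasta-Ulam (FPU) problem \cite{FPU} asks how long a weakly anharmonic chain, started with its energy in the longest waves, stays away from equipartition. We consider the $\alpha$-model
\begin{equation}\label{H}
H_\alpha=\sum_{n=0}^{N-1}\left[\frac{p_n^2}{2}+\frac{(q_{n+1}-q_n)^2}{2}
+\alpha\frac{(q_{n+1}-q_n)^3}{3}\right],
\end{equation}
with $\alpha>0$ and fixed ends, $q_0=q_N=p_0=p_N=0$. The classical initial condition is
\begin{equation}\label{sine}
q_n(0)=A\sin(\pi n/N),\qquad p_n(0)=0 .
\end{equation}
At low energy $E$ it leads to a long-living \emph{quasi-state}, in which the modal energies decrease exponentially with the mode number. The relevant small parameter is
\begin{equation}\label{x}
x\equiv\alpha^2EN^3/\pi^4 .
\end{equation}

Ponno, Christodoulidi, Skokos and Flach \cite{PCSF} described the quasi-state by the spectrum $E_k/E\simeq k^2x^{k-1}$ of the $q$-breather \cite{FIK}. Extrapolating numerical data at $N=32$, they found that the time to equipartition $T^{eq}$ grows as a stretched exponential of $1/E$. They also suggested that stability requires $E=O(N^{-3})$. Their normal form is a leading order one, and they pointed to the lack of complete resonance of the chain as the obstacle to exponential estimates.

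For large $N$, the rigorous lifetimes in the literature are power laws. They are stated for periodic chains, which contain the chain with fixed ends as an invariant subsystem. Bambusi and Ponno \cite{BP06} reached times of order $N^3$ through the Korteweg-de Vries (KdV) equation. For small $x$, Hairer and Lubich \cite{HL} reached $N^2x^{-5/2}$ (see also Ref.~\cite{BCMM}), and Bambusi and Maspero \cite{BM} reached $N^4/x$ through the Toda model. The recent survey \cite{BCM} lists the last result as the longest lifetime proved at fixed $x$. Ref.~\cite{BP26} treats small energies independent of $N$, for times slightly shorter than $1/E$. The KAM and Nekhoroshev theorems apply at fixed $N$ \cite{Rink,HK}, but the estimated thresholds vanish at least exponentially with $N$, and the Nekhoroshev exponent is of order $1/N$ \cite{BCMM,BCM}.

In the present paper we prove a stretched exponential lifetime whose exponent does not depend on $N$. It holds for energies up to $N^{-3}$ divided by a power of $\ln N$, and for most initial data in a thin neighborhood of the family \eqref{sine}.

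Several ideas of the proof come from the theory of Hamiltonian partial differential equations. The use of the initial actions to avoid resonances over long times goes back to Bourgain \cite{Bou}. It was developed in Ref.~\cite{BFG}, applied to generalized KdV equations in Ref.~\cite{BG}, and pushed to times $\exp(c\ln^2\epsilon/\ln|\ln\epsilon|)$, for data of size $\epsilon$, in Ref.~\cite{BCGW}. Modes are introduced one at a time in the constructions of almost periodic solutions of Refs.~\cite{Pos,BGR}. The treatment of high modes through their total action follows the ideas of Refs.~\cite{BGG,BamG}. The diagonal quartic normal form of KdV is classical \cite{KP}. What we add is a decoupling of the lattice tail to a very high order, and an iteration in which each mode costs only a fixed power of the small parameter. A number of modes growing as a power of $N$ can then be frozen. The proof does not rely on the theorems of these works, nor on the integrability of the Toda or KdV systems.

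The paper is organized as follows. The results are stated in Section 2, and the mechanism behind them is described in Section 3. Section 4 contains the proof, and Section 5 some concluding remarks.

\section{Main results}

The Fourier coordinates, frequencies and modal energies are, for $k=1,\dots,N-1$,
\[
(Q_k,P_k)=\sqrt{\frac2N}\sum_{n=1}^{N-1}(q_n,p_n)\sin\frac{\pi kn}{N},\quad
\omega_k=2\sin\frac{\pi k}{2N},\quad E_k=\frac{P_k^2+\omega_k^2Q_k^2}{2}.
\]

\subsection{Initial data}

Fix $0<\lambda<1$ and define the reference spectrum
\begin{equation}\label{ref}
\cE_k\equiv E\,\frac{\omega_k}{\omega_1}\,x^{\lambda(k-1)} .
\end{equation}
The modes are initially independent. The first one is excited as in \eqref{sine}, with $A>0$ and $E_1(0)$ uniformly distributed in $[E/2,E]$. For $k\ge2$, the point $(\omega_kQ_k,P_k)$ is uniformly distributed in the disc $E_k\le\cE_k$.

The perturbation of \eqref{sine} thus carries a fraction $O(x^\lambda)$ of the energy. For $\lambda$ close to one, the slope of its spectrum is close to that of the $q$-breather.

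\subsection{Lifetime of the quasi-state}

\begin{theorem}
There exist $b>0$ and $x_0>0$, depending only on $\lambda$, with the following property. Let $x\le x_0$, and let $L$ be an integer such that
\begin{equation}\label{L}
\max\{\ln N,\ln(1/x)\}\le L\le\big(\min\{N,1/x\}\big)^{b}.
\end{equation}
Then, with probability at least $1-x^b$, the solution of the system \eqref{H} satisfies
\begin{equation}\label{main}
|E_k(t)-E_k(0)|\le x^b\cE_k\quad(1\le k\le L),\qquad
\sum_{k>L}E_k(t)\le x^b\cE_L
\end{equation}
for all times
\begin{equation}\label{time}
|t|\le N^3x^{-\lambda L}.
\end{equation}
\end{theorem}

As long as \eqref{main} holds, the first mode retains almost all the energy, so that \eqref{time} is a lower bound to $T^{eq}$. Two choices of $L$ are of particular interest.

First, let $\alpha$ be fixed and $E=N^{-a}$ with $a>3$. For $0<c<b\min\{1,a-3\}$ and large $N$ one can take $L=\lceil N^c\rceil$, which gives
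\begin{equation}\label{cor1}
T^{eq}\ge\exp(N^c).
\end{equation}
At these energies the lifetimes of Refs.~\cite{BP06,HL,BM} are powers of $N$.

Second, let $N$ be large and $1/N\le x\le(2\ln N)^{-1/b}$. One can take $L=\lfloor x^{-b}\rfloor$, which gives
\begin{equation}\label{cor2}
T^{eq}\ge N^3\exp\left[\left(\frac{\pi^4}{\alpha^2EN^3}\right)^{b}\right].
\end{equation}
This lower bound has the form proposed in Ref.~\cite{PCSF}, with the energy measured in units of $N^{-3}$.

No arithmetic condition is imposed on $N$. On the other hand, the theorem concerns most data, whereas the power laws quoted above hold for all data in their class. In particular it makes no claim on the unperturbed datum \eqref{sine}, which has probability zero.

\section{Phenomenology of the cascade}

This section is only a guide to the proof.

The low frequencies have the form $c_1k-c_3k^3$, up to small corrections. An interaction among low modes is therefore effective only if it conserves the sums of both $k$ and $k^3$. A nontrivial interaction of this kind involves at least five waves.

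Suppose that the modes below $j$ are frozen, and that mode $j$ has amplitude $r_j$. The interactions among the remaining modes act at a rate of order $r_j^3$. The nonlinear frequency shift of mode $j$ is of order $r_j^2$, which is much larger. For most values of $r_j$ the shift detunes the interactions in which mode $j$ takes part, and this mode is frozen too. After $L$ steps the residual rates are below $r_L^2$, which explains the time \eqref{time}.

This picture fails for high modes, where the dispersion relation is no longer cubic. We place a boundary at the mode number $M=L^3$. A resonant transfer across it needs the help of modes whose numbers add up to about $M^{2/3}=L^2$ at least, and is negligible on the time \eqref{time}. The modes beyond $M$ may exchange energy with each other, but their total action stays small.

\section{Theory}

\subsection{Complex modal variables}

Set
\[
\varpi_k=\frac N\pi\omega_k,\qquad \eta=\frac{\pi^2}{24N^2},\qquad
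\Omega_k=\frac{\varpi_k}{\eta}=\frac k\eta-k^3+O(\eta k^5),
\]
and note that $2k/\pi\le\varpi_k\le k$. We use the time $\tau=\pi^3t/(24N^3)$ and the variables
\[
z_k=6\sqrt x\,\frac{\omega_kQ_k+iP_k}{\sqrt{2E}},\qquad
a_k=\frac{z_k}{\sqrt{\varpi_k}},\qquad I_k=|a_k|^2 .
\]
The equations of motion become $\dot a_k=\{a_k,\cH\}=-i\,\partial\cH/\partial a_k^*$, where $\cH=\cH_2+\cH_3$ and
\begin{equation}\label{Hmodes}
\cH_2=\sum_k\Omega_kI_k,\qquad
\cH_3=\frac13\sum_{k_1,k_2,k_3}\Delta_{k_1,k_2,k_3}\prod_{i=1}^3(z_{k_i}+z_{k_i}^*),
\end{equation}
\[
\Delta_{k_1,k_2,k_3}=\delta_{k_1+k_2,k_3}+\delta_{k_2+k_3,k_1}+\delta_{k_3+k_1,k_2}-\delta_{k_1+k_2+k_3,2N}.
\]
This is a rescaling of the usual modal form of \eqref{H}, given e.g.\ in Ref.~\cite{PCSF}. We also define
\[
\rho=x^{\lambda/2},\quad \delta=\frac6\rho\sqrt{\frac x{\varpi_1}},\quad
r_k=\delta\rho^k,\quad \kappa=x^{\lambda(1-\lambda)/200},\quad M=L^3 .
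\]
Then $E_k/\cE_k=I_k/r_k^2$. Initially $a_1>0$, $I_1$ is uniform in $[r_1^2/2,r_1^2]$, and each other $a_k$ is uniform in the disc of radius $r_k$.

The letter $C$ denotes constants that depend at most on $\lambda$. The numbers $b$ and $x_0$ are chosen last. By \eqref{L}, if they are small enough then $L$ is as large as we wish, and for each of the finitely many constants $C$ that occur,
\begin{equation}\label{small}
M^C\kappa\le\kappa^{1/2}\le x^b,\qquad M^C\le N\le e^L,\qquad x\ge e^{-L}.
\end{equation}
Moreover $\rho\le\kappa^{100}$ and $x^{1/2}\le\delta\le8\kappa^{100}$. These inequalities are used freely below.

\subsection{Resonances}

A monomial of degree $d$ is a product of factors $z_{k_i}^{s_i}$, $i=1,\dots,d$, where $s_i=\pm$, $z^+=z$ and $z^-=z^*$. Its \emph{divisor} is $\sum s_i\Omega_{k_i}$. We call it \emph{resonant} if
\begin{equation}\label{res}
\sum s_ik_i=0,\qquad\sum s_ik_i^3=0 .
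\end{equation}

\begin{lemma}\label{lres}
A resonant monomial has the following properties.
\begin{itemize}
\item[(i)] If $d\le4$, it is a product of factors $|z_k|^2$.
\item[(ii)] If $k_1>k_i$ for all $i\ge2$, then $\sum_{i\ge2}k_i\ge k_1+k_1^{2/3}$.
\item[(iii)] Let $j\ge1$ and $y_i=\max\{k_i-j,0\}$. For any ordering of the factors,
\[
y_1-\sum_{i\ge2}y_i\le\frac1{10}\sum_{i\ge1}\min\{k_i,j\}.
\]
\end{itemize}
\end{lemma}

\begin{proof}
(i) The integers $l_i=s_ik_i$ are nonzero and add up to zero. The case $d\le2$ is clear. For $d=3$, $\sum l_i^3=3l_1l_2l_3\ne0$. For $d=4$, $\sum l_i^3=-3(l_1+l_2)(l_1+l_3)(l_2+l_3)$, so the $l_i$ cancel in pairs.

(ii) Among the factors of sign $-s_1$, let $k'$ be the largest mode number and $V$ the sum of the others. Let $U$ be the sum of the mode numbers of sign $s_1$ other than $k_1$. By \eqref{res},
\[
k_1-k'=V-U,\qquad k_1^3-k'^3\le\min\{V^3,k'^2V\}.
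\]
Since $k_1^3-k'^3\ge k_1^2$, we get $V\ge k_1^{2/3}$. Since $k_1^3-k'^3\ge3k'^2(V-U)$, we get $U\ge2V/3$. Finally, $\sum_{i\ge2}k_i=k_1+2U$.

(iii) We may assume that $y\equiv y_1-\sum_{i\ge2}y_i$ is positive. Put $\varphi(k)=k(k^2-j^2/2)$ and $\psi(y)=\frac52j^2y+3jy^2+y^3$. Then
\[
|\varphi(k_i)|\le\psi(y_i)+\tfrac12j^2\min\{k_i,j\},
\]
with equality if $k_i\ge j$. By \eqref{res}, $\varphi(k_1)\le\sum_{i\ge2}|\varphi(k_i)|$. By superadditivity, $\psi(y_1)\ge\psi(y)+\sum_{i\ge2}\psi(y_i)$. Hence $\sum_{i\ge2}\min\{k_i,j\}\ge j+2\psi(y)/j^2$, and
\[
\sum_{i\ge1}\min\{k_i,j\}\ge2j+5y+6y^2/j\ge(5+4\sqrt3)\,y\ge10y.\qedhere
\]
\end{proof}

\subsection{Averaging}

We write homogeneous polynomials with symmetric coefficients $F(K_1,\dots,K_d)$, where $K_i=(k_i,s_i)$, and set
\[
[F]=\max_{K_1,\dots,K_{d-1}}\sum_{K_d}|F(K_1,\dots,K_d)|.
\]
Let $[F]_*$ be the same norm with each coefficient multiplied by $\varpi_{k_{\max}}$, where $k_{\max}=\max k_i$. One has $[\cH_3]\le2$. If $F$ and $\chi$ have degrees $d$ and $d'$, then
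\begin{equation}\label{br}
[\{F,\chi\}]\le dd'\,[F]\,[\chi]_* .
\end{equation}
Indeed, the bracket contracts one mode $k$ with a factor $\pm i\varpi_k$, and one sums first over the chosen free index and then over the contracted one.

Every monomial of $\cH_3$ satisfies the \emph{polygon inequality}: each mode number is at most the sum of the others. This property is preserved by Poisson brackets, so it holds throughout this subsection.

We call a monomial \emph{removable} if the modulus of its divisor is at least $\varpi_{k_{\max}}/(8M^2)$. If $d\le M$ and $k_{\max}\le4M^2$, the divisor equals $\eta^{-1}\sum s_ik_i-\sum s_ik_i^3+O(M^C\eta)$, and the second sum is at most $M^C\ll\eta^{-1}$. Its modulus is then at least $1/2$ unless \eqref{res} holds. Therefore
\begin{equation}\label{dich}
d\le M,\quad k_{\max}\le4M^2\quad\Longrightarrow\quad\text{removable or resonant}.
\end{equation}

For $p\ge0$ let $\|z\|_p=\sum_{k,s}\rho^{-\min\{k,p\}}|z_k^s|$. In complex domains $z$ and $z^*$ are treated as independent.

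\begin{lemma}\label{lav}
There is a real analytic canonical transformation $\cT$ such that, for every $p\ge0$,
\begin{equation}\label{near}
\|\cT^{\pm1}(z)-z\|_p\le M^C\|z\|_p^2\qquad\text{if }\|z\|_p\le M^{-C},
\end{equation}
and $\cH\circ\cT=\cH_2+\sum_{d\ge3}F_d$, with $F_d$ homogeneous of degree $d$ and $[F_d]\le M^{6d}$. For $d\le M$, $F_d$ contains no removable monomial.
\end{lemma}

\begin{proof}
We treat the degrees $d'=3,\dots,M$ in turn. Let $\cH_2+W$ be the current Hamiltonian and $W^r$ the removable part of degree $d'$ of $W$. The equation $\{\cH_2,\chi\}=-W^r$ has a real solution with $[\chi]_*\le8M^2[W^r]$. With $\ad=\{\cdot,\chi\}$, the time one flow of $\chi$ replaces $W$ by
\[
W_+=\sum_{n\ge0}\frac1{n!}\,\ad^n\Big(W-\frac{W^r}{n+1}\Big).
\]
Up to degree $d'$, its only effect is to delete $W^r$.

Put $|W|_u=\sum_d[W_d]u^d$ and $y=d'[\chi]_*u^{d'-2}$. If $y\le1/(2M)$, then
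\[
\sum_{n\ge0}\frac{y^n}{n!}\prod_{i=0}^{n-1}\big(d+i(d'-2)\big)
=\big(1-(d'-2)y\big)^{-d/(d'-2)}\le e^{d/M}.
\]
The coefficients of $W-W^r/(n+1)$ are bounded in modulus by those of $W$, so \eqref{br} gives $|W_+|_u\le|W|_{ue^{1/M}}$.

We start from $u_0=M^{-5}$, where $|\cH_3|_{u_0}\le2u_0^3$, and divide $u$ by $e^{1/M}$ at each step. The bound $2u_0^3$ is preserved, because $u\ge u_0/e$ implies $y\le16e^2M^3u_0\le1/(2M)$. It follows that $[F_d]\le M^{6d}$ and $[\chi]_*\le M^{6d'}$.

By the polygon inequality, the $\|\cdot\|_p$ norm of the vector field of $\chi$ is at most $d'[\chi]_*\|z\|_p^{d'-1}$. Summing over $d'$ gives \eqref{near}.
\end{proof}

From now on $z$ and $a$ denote the new variables. Let $Z$ be the part of $\cH\circ\cT$ of degree at most $M$ that involves only the modes $k\le M$. By \eqref{dich} all its monomials are resonant. By Lemma \ref{lres}(i),
\begin{equation}\label{Z}
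Z=\sum_{k\le M}\Omega_kI_k+\tfrac12I\cdot\mathsf A_0I+\sum_{d=5}^MZ_d .
\end{equation}
In the variables $a$, the moduli of the coefficients of $Z_d$ add up to at most $M^{Cd}$. We claim that, entry by entry,
\begin{equation}\label{twist}
\mathsf A_0=\tfrac23\,\mathrm{Id}+O(M^C\eta).
\end{equation}

The quartic term of \eqref{Z} is produced in the step $d'=3$, by pairs of cubic monomials with mode numbers at most $2M$. All of these are removable. Those with $\sum s_ik_i\ne0$ have divisors of modulus at least $1/(2\eta)$ and contribute $O(M^C\eta)$. The others form the terms $g(a_pa_qa_{p+q}^*+\text{c.c.})$, with divisor $D=3pq(p+q)+O(M^C\eta)$. Up to $O(M^C\eta)$, one has $g^2=4pq(p+q)$ if $p<q$ and $g^2=2p^3$ if $p=q$. The respective contributions are
\[
\frac{g^2}{D}\,(I_pI_q-I_pI_{p+q}-I_qI_{p+q}),\qquad
\frac{g^2}{D}\,(I_p^2-4I_pI_{2p}),
\]
with $g^2/D=4/3$ and $1/3$ to the same accuracy. For $p<k$, the product $I_pI_k$ receives $4/3$ from the pair $\{p,k\}$ and $-4/3$ from the pair $\{p,k-p\}$. Only $\frac13\sum I_k^2$ is left, which proves \eqref{twist}.

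\subsection{Decoupling of the tail modes}

We call \emph{tail} the modes $k>M$, and set $I_>=\sum_{k>M}I_k$.

\begin{lemma}\label{ltail}
As long as $|a_k|\le2r_k$ for $k\le M$ and $I_>\le r_M^2$, the motion generated by $\cH\circ\cT$ satisfies
\[
\Big|\dot a_k+i\frac{\partial Z}{\partial a_k^*}\Big|\le\rho^{L^2/3}r_k\quad(k\le M),
\qquad|\dot I_>|\le\rho^{L^2/3}r_M^2 .
\]
\end{lemma}

\begin{proof}
Write $\hat k=\min\{k,M\}$. Consider a monomial of $F_d$ that is not in $Z$, with $g$ tail factors, and its contribution to $\dot z_k$. The $d-1$ factors left after differentiation satisfy $\sum\hat k_i=\hat k+\Gamma$, with $\Gamma\ge0$ by the polygon inequality. We claim that
\begin{equation}\label{gain}
\delta^{(d-1)/2}\rho^{\Gamma}\le\rho^{\max\{g,2\}L^2/2}
\end{equation}
for all the contributions that matter.

If $g\ge3$, then $\Gamma\ge(g-2)M\ge gL^2/2$. If $g\le2$ and $d>M$, then $\delta^{(d-1)/2}\le\delta^{L^3/2}\le\rho^{L^2}$. There remain the cases $d\le M$, $g=1,2$.

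If $g=1$, the polygon inequality gives $k_{\max}\le M^2$, so the monomial is resonant by \eqref{dich}. Lemma \ref{lres}(ii) gives $\Gamma\ge M^{2/3}=L^2$.

If $g=2$ and $k\le M$, both tail factors are left, so $\Gamma\ge M$.

Let $g=2$ and $k>M$. If the tail factors have opposite signs, the monomial commutes with $I_>$ and can be ignored. Suppose that they have the same sign. If $k_{\max}>4M^2$, the modulus of the divisor would be at least $(\varpi_{k_{\max}}-M^2)/\eta\ge\varpi_{k_{\max}}/(2\eta)$, and the monomial would be removable. So it is resonant by \eqref{dich}. Its other mode numbers then add up to more than $2M$, and $\Gamma\ge M$. This proves \eqref{gain}.

The right hand side of \eqref{gain} is at most $\rho^{L^2/2}N^{-g}$. Moreover $\sum_{k>M}|z_k|\le N\sqrt{I_>}\le Nr_M$, so that
\[
\sum_{k\le M}\frac{2|z_k|}{r_k}+\frac1N\sum_{k>M}\frac{2|z_k|}{r_M}\le M^2 .
\]
The contributions to $\dot z_k$ considered above therefore add up to at most
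\[
N\rho^{\hat k+L^2/2}\sum_{d\ge3}d\,M^{6d}\big(M^2\delta^{1/2}\big)^{d-1}
\le N\rho^{\hat k+L^2/2}\le\frac{\rho^{L^2/3}}{4N}\,r_{\hat k}.
\]
Both estimates follow.
\end{proof}

\subsection{Freezing of the core modes}

We now study the Hamiltonian $Z$ on $\mathbb C^M$, through levels $j=0,1,\dots,L$. Put
\[
R_j=\kappa r_j,\qquad\sigma_j=1-\frac j{2L},\qquad\gamma=1+2L\kappa .
\]
At level $j$ we have a \emph{centre} $\xi\in\mathbb R^M$, with $\xi_k=0$ for $k>j$. The \emph{inner} modes $k\le j$ are written as $a_k=\sqrt{\xi_k+J_k}\,e^{-i\theta_k}$. The \emph{outer} modes $j<k\le M$ keep their Cartesian coordinates. Functions are expanded in the monomials
\[
\prod_{k\le j}J_k^{l_k}e^{-im_k\theta_k}\prod_{k>j}a_k^{u_k}(a_k^*)^{v_k}.
\]
Setting $m_k=u_k-v_k$ for $k>j$ defines the \emph{index} $m\in\mathbb Z^M$. Only indices with $\sum km_k=\sum k^3m_k=0$ are allowed. This condition holds for $Z$ and is preserved by all the operations below.

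The \emph{outer degree} of a monomial is $q=|u|+|v|$, and its \emph{size} is $D=\sum_{k\le j}|m_k|+2|l|+q$. If $F$ has coefficients $c$, we set, for $1/2\le\sigma\le1$,
\begin{equation}\label{norm}
\|F\|_{j,\sigma}=\sum|c|\,e^{\sigma D}R_j^{2|l|+q}\,w_j(m),\qquad
w_j(m)=\prod_{k\le M}\Big(\frac2\kappa\,\rho^{-\min\{k,j\}/10}\Big)^{|m_k|}.
\end{equation}
Vectors and displacements are measured by the maximum norm in the \emph{scaled coordinates} $J_k/R_j^2$, $\theta_k$, $a_k/r_k$, $a_k^*/r_k$. The norm \eqref{norm} gives all outer modes the same radius $R_j$. The weight $w_j$ is what allows us to control each of them on its own, much smaller, scale $r_k$.

\begin{lemma}\label{lest}
Let $j\ge1$.
\begin{itemize}
\item[(i)] If all monomials of $\chi$ have size at most $M^2$, then
\[
\frac1{n!}\|\ad^nF\|_{j,\sigma-1/M}\le\big(M^3R_j^{-2}\|\chi\|_{j,\sigma}\big)^n\|F\|_{j,\sigma}.
\]
\item[(ii)] On the complex domain $|J_k|\le R_j^2$, $|\mathrm{Im}\,\theta_k|\le1/4$ $(k\le j)$, $|a_k|,|a_k^*|\le2r_k$ $(k>j)$, the scaled vector field of $F$ is at most $CR_j^{-2}\|F\|_{j,\sigma}$.
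\end{itemize}
\end{lemma}

\begin{proof}
(i) In the bracket of two monomials the indices add, $2|l|+q$ adds and then drops by two, and the size is at most $D+D'$. The moduli of the coefficients add up to at most $DD'$. Since $w_j$ is submultiplicative and $De^{-\epsilon D}\le1/(e\epsilon)$,
\[
\|\{F,\chi\}\|_{j,\sigma-\epsilon}\le\frac{M^2}{e\epsilon R_j^2}\|F\|_{j,\sigma}\|\chi\|_{j,\sigma}.
\]
Apply this $n$ times with $\epsilon=1/(nM)$, and use $n^n\le e^nn!$.

(ii) The factor $e^{\sigma D}$ absorbs the angles and the integer produced by a derivative. Since $2r_k\le R_j$ for $k>j$, the bound on the inner components is immediate.

Consider the derivative with respect to an outer $a_k^*$; that with respect to $a_k$ is analogous. If $u_k\ge1$, it still contains $a_k$, and its outer factors are bounded by $2r_kR_j^{q-2}$. If $u_k=0$, we bound each outer pair $a_{k'}a_{k'}^*$ by $R_j^2$. There remain $q'-1$ outer factors, where $q'=\sum_{k'>j}|m_{k'}|$, and the factor with mode number $k'$ is at most $(2R_j/\kappa)\rho^{k'-j}$. Apply Lemma \ref{lres}(iii) to the resonant monomial that has $|m_{k'}|$ factors in each mode $k'\le M$, with $k_1=k$. It shows that the product of the remaining factors is at most
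\[
R_j^{q'-1}\rho^{k-j}w_j(m)\le r_kR_j^{q'-2}w_j(m).\qedhere
\]
\end{proof}

A monomial is \emph{active} if $q\le4$ and $(m_1,\dots,m_j)\ne0$. Let $\Pi$ be the projection on active monomials, and let
\[
\cW_j=\big\{a\in\mathbb C^M:\ |I_k-\xi_k|\le\tfrac34R_j^2\ \ (k\le j),\quad
|a_k|\le(\tfrac32-j\kappa)r_k\ \ (k>j)\big\}.
\]
A \emph{normal form of level $j$} consists of a centre $\xi$ and an injective canonical map $\Phi_j:\cW_j\to\cW_0$ such that $Z\circ\Phi_j=h+P$, where
\begin{equation}\label{h}
h=\text{const}+\nu\cdot(I-\xi)+\tfrac12(I-\xi)\cdot\mathsf A(I-\xi),
\end{equation}
the entries of $\mathsf A-\mathsf A_0$ are at most $2j\kappa$ in modulus, and
\begin{equation}\label{ind}
\|P\|_{j,\sigma_j}\le\kappa R_j^4,\qquad\|\Pi P\|_{j,\sigma_j}\le\rho^5R_j^4 .
\end{equation}
Formula \eqref{Z} is a normal form of level $0$, with $\Phi_0$ the identity. Indeed $\Pi=0$, and each factor has weight at most $2e\delta$, so that $\|P\|_{0,1}\le M^C\delta^5\le\kappa^5\delta^4=\kappa R_0^4$.

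Suppose that a normal form of level $j-1$ is given, and write $R=R_{j-1}$ and $\sigma=\sigma_{j-1}$. Its \emph{children} are the half-open cubes of the grid $R_j^2\mathbb Z^j$, in the space of $(I_1,\dots,I_j)$, that meet the box
\begin{equation}\label{box}
|I_k-\xi_k|\le(\tfrac12+\kappa)R^2\quad(k<j),\qquad0\le I_j\le\gamma^2r_j^2 .
\end{equation}
The centre $\xi'$ of a child, completed by zeros, satisfies $|\xi'-\xi|_\infty\le R^2$.

Let $G$ be the sum of the monomials of $P$ that have $q\le4$ and are not active. By Lemma \ref{lres}(i), $G$ depends only on the actions. Expand it around any point within distance $R^2$ of $\xi$. Since $e^{2\sigma}\ge2$, its Taylor coefficients $c$ satisfy
\begin{equation}\label{G}
\sum|c|\,\big(e^{2\sigma}R^2/2\big)^{\deg}\le\kappa R^4 .
\end{equation}
At such a point the first derivatives of $G$ are therefore at most $\kappa R^2$, and the second ones at most $2\kappa$. We attach to each child the frequency vector
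\begin{equation}\label{nu}
\nu'=\nabla(h+G)(\xi'),\qquad\text{which satisfies}\qquad|\nu'-\nu|_\infty\le(L+1)R^2 .
\end{equation}
Let $\mathcal M_j$ be the set of $m\in\mathbb Z^M$ with $\sum_k|m_k|\le M^2$, $\sum_{k>j}|m_k|\le4$ and $(m_1,\dots,m_j)\ne0$. A child is \emph{good} if
\begin{equation}\label{good}
\xi'_j\ge\kappa r_j^2,\qquad|m\cdot\nu'|\ge R_j^2/\kappa\quad\text{for all }m\in\mathcal M_j .
\end{equation}

\begin{lemma}\label{lstep}
For each good child there is a normal form of level $j$ with centre $\xi'$, frequency vector $\nu'$ and $\Phi_j=\Phi_{j-1}\circ\Psi_j$. The maps $\Psi_j^{\pm1}$ are defined on $\cW_j$. In scaled coordinates they move points by at most $\kappa$, and their derivatives have norm at most $2$. They commute with the rotations $a_k\mapsto e^{ik\vartheta}a_k$.
\end{lemma}

\begin{proof}
\emph{Change of scale.} Let $h'$ be the second order Taylor polynomial of $h+G$ at $\xi'$. It has the form \eqref{h} required at level $j$. By \eqref{G}, the Taylor remainder has norm $\|\cdot\|_{j,\sigma}$ at most $(2\rho^2)^3\kappa R^4$.

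We rewrite $P-G$ in the variables of level $j$. Moving the centre of $J_1,\dots,J_{j-1}$ does not increase the norm, because $R^2+e^{2\sigma}R_j^2\le e^{2\sigma}R^2$. For mode $j$,
\[
a_j^u(a_j^*)^v=(\xi'_j+J_j)^{(u+v)/2}e^{-i(u-v)\theta_j}.
\]
We have $e^{2\sigma}R_j^2\le e^2\kappa\xi'_j$ and $\xi'_j\le2r_j^2$. The binomial series, taken with absolute values at $|J_j|=e^{2\sigma}R_j^2$, is thus at most
\[
\big(\xi'_j/(1-e^2\kappa)\big)^{(u+v)/2}\le(2r_j)^{u+v}.
\]
Each old outer factor had weight $e^\sigma R$, and now has weight at most $2e^\sigma r_j$, angle included. It also increases $w$ by at most $\rho^{-1/10}$. Altogether it multiplies the norm by at most $2\rho^{9/10}/\kappa\le\rho^{0.88}$.

Every monomial of $P-G$ either is active or has $q\ge5$. By \eqref{ind}, the Hamiltonian takes the form $h'+P'$ with
\begin{equation}\label{Pp}
\|P'\|_{j,\sigma}\le\big(\rho^{4.4}\kappa+\rho^5+8\rho^6\kappa\big)R^4\le\rho^{1/4}R_j^4 ,
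\end{equation}
where we used $R_j=\rho R$.

\emph{Elimination of the active terms.} All norms and projections now refer to level $j$. Let $F$ be the part of $\Pi P'$ of size at most $M^2$. Its indices lie in $\mathcal M_j$. By \eqref{good}, the equation $\{\nu'\cdot I,\chi\}=-F$ has a real solution with $\|\chi\|\le\kappa R_j^{-2}\|\Pi P'\|$.

Let $h_2$ be the quadratic part of $h'$, so that $\|h_2\|\le CM^2R_j^4$. The time one flow of $\chi$ replaces $P'$ by
\[
P'_+=P'-F+\sum_{n\ge1}\frac1{n!}\,\ad^n\Big(h_2+P'-\frac F{n+1}\Big).
\]
Lower $\sigma$ by $1/M$. By Lemma \ref{lest}(i) the series has norm at most $M^C\kappa\|\Pi P'\|$, while $\Pi P'-F$ has norm at most $e^{-M}\|\Pi P'\|\le\kappa\|\Pi P'\|$. Hence
\[
\|\Pi P'_+\|\le\kappa^{1/2}\|\Pi P'\|,\qquad\|P'_+\|\le\|P'\|+\kappa^{1/2}\|\Pi P'\| .
\]
We perform this step $n_0=\lceil1000/(1-\lambda)\rceil$ times, always with the same $h'$. The perturbation stays below $2\rho^{1/4}R_j^4\le\kappa R_j^4$. Since $\kappa^{n_0/2}\le\rho^5$ and $n_0/M\le1/(2L)$, we obtain \eqref{ind}.

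Let $\Psi_j$ be the composition of these flows. By Lemma \ref{lest}(ii), each scaled vector field is at most $C\kappa\rho^{1/4}$. So $\Psi_j^{\pm1}$ are defined on the complex $1/8$-neighborhood of $\cW_j$, and move points by at most $\kappa$. The Cauchy estimate bounds their derivatives. By \eqref{box}, $\Psi_j(\cW_j)\subset\cW_{j-1}$. Finally, each $\chi$ commutes with $\sum kI_k$, which generates the rotations.
\end{proof}

\subsection{Role of nonlinear detuning}

Take a point of the polydisc $|a_k|\le(1+\kappa)r_k$, $k\le M$, and apply the following procedure for $j=1,\dots,L$. Select the child that contains the current values of $(I_1,\dots,I_j)$. If it is good, apply its map $\Psi_j^{-1}$ to the point; otherwise stop. After step $j$,
\begin{equation}\label{start}
|I_k-\xi_k|\le(\tfrac12+\kappa)R_j^2\quad(k\le j),\qquad|a_k|\le\gamma r_k\quad(k>j).
\end{equation}
The actions thus lie in the next box \eqref{box}, and the procedure is well defined.

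Let $\mathcal B$ be the set of points that meet a child which is not good. It is invariant under the rotations of Lemma \ref{lstep}. Let $\mu$ be the Lebesgue measure on $\mathbb C^M$, normalized so that the polydisc $|a_k|\le r_k$ has measure one.

\begin{lemma}\label{lmeas}
$\mu(\mathcal B)\le M^C\kappa$.
\end{lemma}

\begin{proof}
A \emph{path} of length $j$ is a sequence of $j$ successive children, of which the first $j-1$ are good. By \eqref{box}, the number of children at level $s$ of any given normal form is at most
\[
\mathcal N_s=\gamma^{3s}R_{s-1}^{2(s-1)}r_s^2/R_s^{2s}.
\]
The maps $\Psi_s$ are injective and preserve $\mu$. By \eqref{start}, the points that follow a given path of length $j$ have measure at most
\[
\frac{\gamma^{2M}R_j^{2j}}{r_1^2\cdots r_j^2}\le
\frac{\gamma^{2M+3L^2}}{\mathcal N_1\cdots\mathcal N_j}\le\frac2{\mathcal N_1\cdots\mathcal N_j}.
\]
It is therefore enough to count paths.

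The children of a normal form make a rectangular array, and each row has at least $\kappa^{-2}$ cubes. The first condition in \eqref{good} excludes a fraction at most $2\kappa$ of them.

Fix $m\in\mathcal M_j$, and let $m_i$ be its first nonzero component, so that $i\le j$. Denote by $\nu^{(s)}$ the frequency vectors along a path. By \eqref{nu},
\[
|m\cdot(\nu^{(s)}-\nu^{(s-1)})|\le M^2(L+1)R_{s-1}^2\le(R_{s-1}^2-R_s^2)/\kappa .
\]
Hence a path that violates \eqref{good} for this $m$ at level $j$ satisfies
\begin{equation}\label{alive}
|m\cdot\nu^{(s)}|<R_s^2/\kappa
\end{equation}
at \emph{every} level $s\le j$.

Let $i\le s\le j$, fix the path up to level $s-1$, and move the child along a row in the direction $I_i$. By \eqref{twist} and \eqref{G},
\[
\Big|\frac{\partial}{\partial I_i}\,m\cdot\nabla(h+G)-\frac23m_i\Big|
\le M^2\big(M^C\eta+2L\kappa\big)\le\frac16 .
\]
This derivative has a constant sign and modulus at least $1/2$. The centres are spaced by $R_s^2$, so at most $5/\kappa$ cubes of the row satisfy \eqref{alive}. This is a fraction at most $5\kappa$. It follows that at most $(5\kappa)^{j-i+1}\mathcal N_1\cdots\mathcal N_j$ paths violate \eqref{good} for this $m$ at level $j$.

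For given $i$, there are at most $(2M^2+1)^{j-i+1}(2M+1)^4$ such vectors $m$. Therefore
\[
\mu(\mathcal B)\le2\sum_{j=1}^L\Big[2\kappa+(2M+1)^4\sum_{i=1}^j
\big(5\kappa(2M^2+1)\big)^{j-i+1}\Big]\le M^C\kappa.\qedhere
\]
\end{proof}

\subsection{Long term stability of the quasi-state}

We can now prove the theorem.

\emph{Probability.} Fix the initial values of the tail modes. On the complex polydisc of radii $2r_k$ for the other modes, one has $\|z\|_M\le M^2\delta$. By \eqref{near}, $\cT^{-1}$ changes each $a_k$, $k\le M$, by at most $M^C\delta r_k$ there. The transformed initial datum thus satisfies $|a_k|\le(1+\kappa)r_k$ for $k\le M$. By \eqref{near} again, it also satisfies $\sqrt{I_>}\le(2\rho+M^C\delta)r_M\le r_M/2$.

The first $M$ components of the initial datum lie on the slice $S=\{a_1>0\}$. Their law has convex support, and density at most $2$ with respect to
\[
d\mu_S=\frac{dI_1}{r_1^2}\prod_{k=2}^M\frac{d^2a_k}{\pi r_k^2}.
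\]
By rotation invariance, $\mu_S(\mathcal B\cap S)=\mu(\mathcal B)$.

Consider the map that applies $\cT^{-1}$, keeps the first $M$ components, and rotates the result back to $S$. By the Cauchy estimate, it is $M^C\delta$-close to the identity, together with its first derivatives, in the coordinates $a_k/r_k$. So it is injective on the support, and its Jacobian with respect to $\mu_S$ is at least $1/2$. The transformed datum therefore falls in $\mathcal B$ with probability at most $4\mu(\mathcal B)\le x^b$.

\emph{Confinement.} For any other datum the procedure reaches level $L$. It provides a map $\Phi_L$ and an initial point satisfying \eqref{start} with $j=L$. We follow the solution in these coordinates as long as it stays in $\cW_L$ and $I_>\le r_M^2$. Lemma \ref{ltail} applies during this time, since $\Phi_L(\cW_L)\subset\cW_0$.

The passage from the scaled coordinates of one level to those of the next has derivative at most $\rho^{-2}$. Indeed, the old inner actions are rescaled by this factor, and the new polar coordinates cost $C\kappa^{-2}$ by \eqref{good}. With Lemma \ref{lstep}, the derivative of $\Phi_L^{-1}$ is at most $(2\rho^{-2})^L\le\rho^{-3L}$. The solution thus obeys the equations of $h+P$ up to a scaled error $\rho^{L^2/3-3L}$.

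The flow of $h$ preserves all the actions. By Lemma \ref{lest}(ii) and \eqref{ind}, the quantities $J_k/R_L^2$ ($k\le L$) and $|a_k|/r_k$ ($L<k\le M$) change at a rate at most
\[
C\kappa R_L^2+\rho^{L^2/3-3L}\le\kappa\rho^{2L}.
\]
For $|\tau|\le2\rho^{-2L}$ they change by at most $2\kappa$, and by Lemma \ref{ltail} so does $I_>/r_M^2$. The solution cannot reach the boundary of the region in this time, which contains the interval \eqref{time}.

\emph{Modal energies.} Let $k\le L$. In the coordinates of level $L$, $I_k$ changes by at most $2\kappa R_L^2$. Each map $\Psi_j$ changes $I_k$ by at most $4\kappa r_k^2$. Along the motion $\|z\|_{L+1}\le M^2\delta$, so by \eqref{near} the map $\cT$ changes $I_k$ by at most $M^C\delta r_k^2$. In the original variables we obtain
\[
|I_k(\tau)-I_k(0)|\le M^C\kappa r_k^2\quad(k\le L),\qquad
\sum_{k>L}|z_k(\tau)|\le2M^2\delta\rho^{L+1}=2M^2\rho\,r_L .
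\]
Since $E_k/\cE_k=I_k/r_k^2$ and $E_k/\cE_L=|z_k|^2/(\varpi_Lr_L^2)$, the estimates \eqref{main} follow from \eqref{small}. \qed

\section{Concluding remarks}

We have proved that typical quasi-states of the $\alpha$-model live for a stretched exponential time at every energy $E=N^{-a}$, $a>3$. The lack of complete resonance noted in Ref.~\cite{PCSF} is overcome in two ways. Among the low modes, the dispersion leaves only interactions of five or more waves, and the nonlinear frequency shifts detune them. Among the high modes no control of the resonances is needed, because only their total action matters.

Some questions remain open. The exponent $b$ is small and has not been optimized, so the theorem gives no quantitative prediction at $N=32$. No upper bound to $T^{eq}$ is proved. The unperturbed datum \eqref{sine} depends on one parameter only, while Lemma \ref{lmeas} uses the action of each core mode as a separate parameter. Finally, \eqref{L} requires $x\to0$ as $N\to\infty$, although only as an inverse power of $\ln N$. To reach a fixed value of $x$, one would presumably have to combine the present scheme with the closeness of the chain to the Toda model.

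\begin{thebibliography}{99}

\bibitem{FPU} E. Fermi, J. Pasta and S. Ulam, Los Alamos report LA-1940 (1955).

\bibitem{PCSF} A. Ponno, H. Christodoulidi, Ch. Skokos and S. Flach, Chaos {\bf 21}, 043127 (2011).

\bibitem{FIK} S. Flach, M. V. Ivanchenko and O. I. Kanakov, Phys. Rev. Lett. {\bf 95}, 064102 (2005).

\bibitem{BP06} D. Bambusi and A. Ponno, Commun. Math. Phys. {\bf 264}, 539-561 (2006).

\bibitem{HL} E. Hairer and Ch. Lubich, Arch. Ration. Mech. Anal. {\bf 205}, 993-1029 (2012).

\bibitem{BCMM} D. Bambusi, A. Carati, A. Maiocchi and A. Maspero, arXiv:1406.4066.

\bibitem{BM} D. Bambusi and A. Maspero, J. Funct. Anal. {\bf 270}, 1818-1887 (2016).

\bibitem{BCM} D. Bambusi, A. Carati and A. Maiocchi, arXiv:2606.07018.

\bibitem{BP26} D. Bambusi and A. Ponno, arXiv:2609.23119.

\bibitem{Rink} B. Rink, Commun. Math. Phys. {\bf 261}, 613-627 (2006).

\bibitem{HK} A. Henrici and T. Kappeler, Chaos {\bf 19}, 033120 (2009).

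\bibitem{Bou} J. Bourgain, J. Anal. Math. {\bf 80}, 1-35 (2000).

\bibitem{BFG} J. Bernier, E. Faou and B. Gr\'ebert, arXiv:1812.11414.

\bibitem{BG} J. Bernier and B. Gr\'ebert, arXiv:2006.04397.

\bibitem{BCGW} J. Bernier, N. Camps, B. Gr\'ebert and Z. Wang, arXiv:2310.16476.

\bibitem{Pos} J. P\"oschel, Ergodic Theory Dynam. Systems {\bf 22}, 1537-1549 (2002).

\bibitem{BGR} J. Bernier, B. Gr\'ebert and T. Robert, arXiv:2412.11845.

\bibitem{BGG} G. Benettin, L. Galgani and A. Giorgilli, Commun. Math. Phys. {\bf 121}, 557-601 (1989).

\bibitem{BamG} D. Bambusi and B. Gr\'ebert, Duke Math. J. {\bf 135}, 507-567 (2006).

\bibitem{KP} T. Kappeler and J. P\"oschel, \emph{KdV \& KAM}, Springer, 2003.

\end{thebibliography}
\end{document}
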